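# Volumes of balls in universal covers, and Loewner's inequality for all aspherical surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the universal cover of a closed surface with non-positive Euler characteristic contains, for every radius, a disc at least as large as the corresponding disc for a constant-curvature metric of the same total area. This settles the generalized Geroch and Schoen conjectures in dimension two, and shows that every such surface satisfies Loewner's systolic inequality. In higher dimensions we prove both conjectures, for all radii, in the conformal classes of flat and hyperbolic metrics and in a neighbourhood of these metrics. For the latter result we expand the mean volume of balls after adding an implicit correction to the model distance. The sign of the second-order term is found by decomposing symmetric two-tensors and separating variables on geodesic spheres.

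*Key Words:* Macroscopic scalar curvature, Volumes of balls, Systolic inequalities, Conformal geometry.

## 1. Introduction

Let $(M^n,g)$ be a closed connected Riemannian manifold. Denote by $V_g(p,r)$ the volume of the ball of centre $p$ and radius $r$ in the universal cover $\tilde M$, and set $V_g(r)=\max_pV_g(p,r)$. For small radii these volumes are governed by the scalar curvature:
$$V_g(p,r)=\omega_nr^n\Big(1-\frac{R_g(p)}{6(n+2)}r^2+O(r^4)\Big).$$
An upper bound on $V_g(r)$ at a fixed radius is therefore a macroscopic form of a lower bound on $R_g$.

For $\sigma\in\{0,1\}$ let $b(r)$ be the volume of a ball in the simply connected space of curvature $-\sigma$:
$$b(r)=|S^{n-1}|\int_0^rs(\ell)^{n-1}d\ell,\qquad s(\ell)=\ell\ \text{ if }\sigma=0,\qquad s(\ell)=\sinh\ell\ \text{ if }\sigma=1 .$$
The following statements, due to Gromov and Guth, are known as the *generalized Geroch* and *generalized Schoen conjectures*; see [Gr86], [Gu10], [Gu11].

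**(G)** ($\sigma=0$) Every metric $g$ on the torus $T^n$ satisfies $V_g(r)\ge b(r)$ for all $r>0$.

**(S)** ($\sigma=1$) If $(M,g_0)$ is hyperbolic and $\mathrm{Vol}(g)\le\mathrm{Vol}(g_0)$, then $V_g(r)\ge b(r)$ for all $r>0$.

As $r\to0$, (G) gives the theorem of Schoen–Yau and Gromov–Lawson that tori carry no metric of positive scalar curvature, and (S) gives Schoen's volume conjecture. As $r\to\infty$, they correspond to the theorem of Burago–Ivanov on asymptotic volume [BI95], and to the entropy inequalities of Katok [Kat82] and Besson–Courtois–Gallot [BCG95].

At a fixed radius the general results lose a constant. Guth [Gu11] proved (G) up to a dimensional factor, and (S) at $r=1$ when $\mathrm{Vol}(g)/\mathrm{Vol}(g_0)$ is below a dimensional constant; see [BK19] and [BS21] for extensions. For surfaces, Karam [Kar15] obtained (S) for all $r\geq1$, again when the ratio of the areas is small. To our knowledge the sharp statements were open even for $n=2$. Our first theorem proves them in that dimension.

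**Theorem 1.1.** *Let $(M,g)$ be a closed surface with $\chi(M)\le0$, and let $\bar K=2\pi\chi(M)/\mathrm{Area}(g)$. For every $r>0$, $V_g(r)$ is at least the area of a disc of radius $r$ in the simply connected surface of curvature $\bar K$. Equality for one value of $r$ forces $g$ to have constant curvature.*

Let $\mathrm{sys}(g)$ be the length of a shortest non-contractible loop. Loewner proved that $\mathrm{sys}^2\le\frac2{\sqrt3}\mathrm{Area}$ on the two-torus (see [Pu52]), and it is a long-standing question whether the same bound holds on every aspherical surface. Gromov [Gr83] obtained it with constant $4/3$. Loewner's constant was known for:

- the Klein bottle [Ba86];
- hyperelliptic surfaces [KS06];
- genus at least $20$ [KS05], a threshold slightly lowered in [LS24];
- non-positively curved metrics [KS24].

**Corollary 1.2.** *If $\chi=\chi(M)<0$, every metric on the closed surface $M$ satisfies*
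$$\frac{\mathrm{sys}(g)^2}{\mathrm{Area}(g)}\le\frac{2}{\pi|\chi|}\operatorname{arccosh}^2(1+|\chi|)<1.105 .$$
*In particular, Loewner's inequality holds on every closed surface other than $S^2$ and $\mathbb{RP}^2$.*

In higher dimensions we have the following.

**Theorem 1.3.** *Let $(M^n,g_0)$, $n\ge3$, be closed with constant curvature $-\sigma$. Let $g$ be a metric on $M$, with $\mathrm{Vol}(g)\le\mathrm{Vol}(g_0)$ if $\sigma=1$. Assume that either*

(i) *$g$ is conformal to $g_0$, or*

(ii) *$\|g-g_0\|_{C^k}$ is less than a constant depending only on $(M,g_0)$, where $k=k(n)$.*

*Then $V_g(r)\ge b(r)$ for all $r>0$. Equality for one value of $r$ forces $g$ to have constant curvature $-\sigma$.*

**Remark 1.4.** (a) The neighbourhood in (ii) does not depend on $r$. The limit $r\to0$ recovers the local rigidity results for scalar curvature in [FM75], [Ko78] and [BCG91]. The limit $r\to\infty$ corresponds to the second variation of the entropy, studied by Flaminio [Fl95].

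(b) Part (i) remains true if $g_0$ only has sectional curvature at most $-\sigma$; see Proposition 4.4.

(c) We do not prove (G) or (S) for arbitrary metrics in dimension $n\ge3$.

Our approach adapts an idea of Freguglia and Malchiodi [FM24] for the Yamabe problem on conical manifolds. They add to the standard bubble a correction solving a linearized equation. They then find the sign of the second-order term without computing the correction, by decomposing the metric variation and using Fourier analysis on the link.

Here the cone is a geodesic ball in polar coordinates, and the distance function plays the role of the bubble. After a diffeomorphism we write $g=g_0(e^h\cdot,\cdot)$ with $h=T+2\varphi g_0$, where $T$ is a $tt$-tensor. We correct the model distance $\ell$ to $\ell+d_1+d_2$ by solving the eikonal equation to second order. The mean of $V_g(\cdot,r)$ is then at least $b(r)+b'(r)\mathcal Q_r(h)$, up to cubic errors, for a quadratic form $\mathcal Q_r$. If $T$ is an eigentensor of the Einstein operator with eigenvalue $\kappa$, we find
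$$\mathcal Q_r(T)=\frac{\kappa\,\|T\|^2}{2n(n+2)}\int_0^r\frac{s(t)\,s(r-t)}{s(r)}\,\Psi(t)\,dt, \tag{1.1}$$
where $\Psi$ is the primitive of a spherical function. A Sturm comparison shows that $\Psi>0$. The bending of the rays encoded in the correction is essential: without it the sign on a torus is the opposite one (Remark 3.4).

The conformal part of $\mathcal Q_r$ is a sum of squares, and it stays non-negative when the rays are not bent. This has a nonlinear counterpart, which gives Theorems 1.1 and 1.3 (i). As in the work of Loewner, Pu and Katok, we average over the geodesics of the background metric; averages of discs also appear in [KS24]. The additional point is to run those geodesics at unit speed for $g$, so that the integrand becomes stationary and Jensen's inequality applies at every radius.

Section 2 contains the background on tensors and an ODE lemma. In Section 3 we construct the correction and prove that $\mathcal Q_r$ is positive. Section 4 controls the errors uniformly in $r$. Its last subsection treats conformal metrics and surfaces, and can be read independently.

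## 2. Some background material

Until Subsection 4.3 we assume that $n\ge3$ and that $g_0$ has constant curvature $-\sigma$. If $\sigma=0$ we pass to a finite cover and assume that $M$ is a torus. Norms and derivatives refer to $g_0$. We write $\bar f$ for the mean of $f$ on $(M,g_0)$ and $\|f\|^2=\overline{|f|^2}$. In particular, $\bar V_g(r)$ is the mean of $V_g(\cdot,r)$.

In polar coordinates $(\ell,\theta)$ about $p\in\tilde M$ one has $g_0=d\ell^2+s^2g_{S^{n-1}}$. The operators $\nabla_\theta,\Delta_\theta$ are those of the unit sphere, and $\perp$ denotes the component orthogonal to $\partial_\ell$. The symbol $\mathbb E$ denotes the mean over $(p,\theta)$ in the unit tangent bundle $SM$, with respect to Liouville's measure. This measure is invariant under the geodesic flow and under $\theta\mapsto-\theta$.

### 2.1. Decomposition of the metric

Set $m=100(n+6)$ and $k=m+3$. The next lemma is a version of the classical slice theorem.

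**Lemma 2.1.** *Let $\eta>0$. Let $g$ be sufficiently $C^k$-close to $g_0$, with $\mathrm{Vol}(g)=\mathrm{Vol}(g_0)$ if $\sigma=1$. After pulling back $g$ by a diffeomorphism and, if $\sigma=0$, replacing $g_0$ by a nearby translation-invariant metric, one has*
$$g=g_0(e^h\cdot,\cdot),\qquad h=T+2\varphi g_0,\qquad \operatorname{tr}T=0,\quad\operatorname{div}T=0,\quad\overline{e^{n\varphi}}=1,\quad\|h\|_{C^m}\le\eta .$$
*Moreover $\bar T=0$ if $\sigma=0$.*

*Proof.* For a small vector field $X\in C^{m+1,1/2}$, let $T$ be the trace-free part of $\log\big(g_0^{-1}(\exp X)^*g\big)$. The map $(X,g)\mapsto\operatorname{div}T\in C^{m-1,1/2}$ is of class $C^1$. Its derivative in $X$ at $(0,g_0)$ is the divergence of the trace-free part of $\mathcal L_Xg_0$. This operator is elliptic and self-adjoint, and its kernel consists of the conformal Killing fields.

By Bochner's formula, the kernel is trivial if $\sigma=1$ and consists of the translations if $\sigma=0$. In the first case the implicit function theorem applies directly.

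In the second case $\operatorname{div}T$ always has zero mean. We take $X$ with zero mean, add the conformal class of the translation-invariant metric as an unknown, and add $\bar T=0$ as an equation. After solving, we scale the flat metric to have the volume of $g$. Since $d\mu_g=e^{n\varphi}d\mu_{g_0}$, the lemma follows. ∎

The flat metrics occurring here lie in a compact set, so all constants below are uniform. We put
$$\varepsilon^2=\|T\|^2+\|\varphi\|^2,\qquad\tau=\|h\|_{C^6}.$$
Sobolev's inequality, interpolation between $L^2$ and $H^m$, and the volume normalization give
$$\tau\le C\varepsilon^{0.99},\qquad\bar\varphi+\tfrac n2\|\varphi\|^2=O(\tau^3),\qquad|\bar\varphi|\le C\tau\|\varphi\| . \tag{2.1}$$

The Einstein operator $-\Delta-2\sigma$ preserves $tt$-tensors. On the tensors of Lemma 2.1 its eigenvalues satisfy $\kappa\ge\kappa_0>0$. For $\sigma=0$ this holds because $\bar T=0$. For $\sigma=1$ one can take $\kappa_0=n-2$, by the identity [Ko78]
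$$\tfrac12\|\nabla_kT_{ij}-\nabla_iT_{kj}\|^2=\|\nabla T\|^2-n\|T\|^2 .$$

### 2.2. Transverse-traceless tensors on geodesic spheres

**Lemma 2.2.** *Let $T$ be a $tt$-tensor and $a=T(\partial_\ell,\partial_\ell)$.*

(i) *For every $C^1$ function $f$ on $\tilde M\setminus\{p\}$,*
$$\int T(\partial_\ell,\nabla f)\,d\theta=\Big(\partial_\ell+n\frac{s'}s\Big)\int fa\,d\theta .$$
*In particular $\int a\,d\theta=0$ for all $\ell$.*

(ii) *If $(-\Delta-2\sigma)T=\kappa T$ and $\Lambda=\kappa+(2n+2)\sigma$, then*
$$-\Delta_\theta a=s^2\partial_\ell^2a+(n+3)ss'\partial_\ell a+(2n+\Lambda s^2)a .$$

*Proof.* Since $\nabla\partial_\ell=\frac{s'}s(g_0-d\ell^2)$, we have
$$\operatorname{div}\big(fT(\partial_\ell,\cdot)\big)=T(\partial_\ell,\nabla f)-\frac{s'}sfa .$$
The divergence theorem on spherical shells gives the formula in (i). For $f=1$ it says that $s^n\int a\,d\theta$ is constant, hence zero.

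The field $Y=s\partial_\ell$ satisfies $\nabla Y=s'\,\mathrm{Id}$ and $\Delta Y=\sigma Y$. As $T$ is $tt$, it follows that
$$\Delta\big(T(Y,Y)\big)=(\Delta T+2\sigma T)(Y,Y).$$
Thus $\Delta(s^2a)=-\kappa s^2a$, which is (ii) in polar coordinates. ∎

For $\Lambda>0$, let $\psi_\Lambda$ be the regular solution of
$$\psi''+(n+3)\frac{s'}s\psi'+\Lambda\psi=0,\qquad\psi(0)=1, \tag{2.2}$$
and set $\Psi_\Lambda(t)=\int_0^t\psi_\Lambda$. We bound $\Psi_\Lambda$ by comparing consecutive arches, a method going back to Sturm.

**Lemma 2.3.** *For all $t>0$ one has $\Psi_\Lambda(t)\ge\frac18\min\{t,\Lambda^{-1/2}\}$.*

*Proof.* The quantity $\psi'^2+\Lambda\psi^2$ is non-increasing, so $\psi\ge1-\sqrt\Lambda\,t$. Hence the first zero $t_1$ of $\psi$, if there is one, is at least $\Lambda^{-1/2}$. The claim follows for $t\le t_1$, and also $\Psi(t_1/2)\ge\frac14\Lambda^{-1/2}$.

Let $\nu=n+3$. The function $y=s^{\nu/2}\psi$ solves
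$$y''+\Big(\Lambda-\frac{\sigma\nu^2}4-\frac{\nu(\nu-2)}{4s^2}\Big)y=0,$$
whose coefficient is increasing. Let $0=t_0<t_1<\dots$ be the zeros of $y$. Sturm's comparison, applied to $|y(t_j+x)|$ and $|y(t_j-x)|$, gives $t_{j+1}-t_j\le t_j-t_{j-1}$ and
$$|\psi(t_j+x)|\le\Big(\frac{s(t_j-x)}{s(t_j+x)}\Big)^{\nu/2}|\psi(t_j-x)|\qquad\text{for }0\le x\le t_{j+1}-t_j .$$
So the areas $A_j=\int_{t_j}^{t_{j+1}}|\psi|$ decrease, and $\Psi(t)\ge A_0-A_1$ for $t\ge t_1$. For $j=1$ and $x\ge t_1/2$ the factor above is at most $3^{-\nu/2}<\frac12$. Therefore $A_0-A_1\ge\frac12\Psi(t_1/2)$. ∎

## 3. Formal expansion of the volume of balls

Let $g=g_0(e^h\cdot,\cdot)$, where $h$ is for the moment any small symmetric tensor. Put $\varphi=\frac1{2n}\operatorname{tr}h$ and $a=h(\partial_\ell,\partial_\ell)$.

### 3.1. Construction of the correction

We look for an approximate solution $u=\ell+d_1+d_2$ of $|du|_g=1$, with $d_1$ linear and $d_2$ quadratic in $h$. Expanding $e^{-h}(du,du)$ leads to
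$$\partial_\ell d_1=\tfrac12a, \tag{3.1}$$
$$\begin{aligned}\partial_\ell d_2&=-\tfrac12|\nabla d_1|^2+h(\partial_\ell,\nabla d_1)-\tfrac14|h\partial_\ell|^2\\&=\tfrac14|h\partial_\ell|^2-\tfrac18a^2-\tfrac12\big|\nabla^\perp d_1-(h\partial_\ell)^\perp\big|^2 .\end{aligned} \tag{3.2}$$
We define $d_1,d_2$ by these equations, with $d_1=d_2=0$ at $\ell=0$. The last square in (3.2) is the length saved by bending the ray.

Set $\tau_r=\tau$ if $\sigma=1$, and $\tau_r=\tau(1+r)^2$ if $\sigma=0$.

**Lemma 3.1.** *If $\tau_r$ is small, then for $\ell\le2r$ one has $|\nabla d_1|\le C\tau_r$, $|\nabla d_2|\le C\tau_r^2$, and*
$$\operatorname{dist}_g\big(p,(\ell,\theta)\big)\le\hat u:=\ell+d_1+d_2+C_0\tau_r^3\ell .$$

*Proof.* Let $\zeta=e^\ell$ if $\sigma=1$ and $\zeta=1+\ell$ if $\sigma=0$. In a frame parallel along the rays, $|\nabla_\theta^jh|\le C\tau\zeta^j$ for $j\le2$. By (3.1), for $j=1,2$, the quantity $s^{-1}|\nabla^j_\theta d_1|$ is at most $C\tau\zeta^{j-1}$ if $\sigma=1$, and at most $C\tau\zeta^j$ if $\sigma=0$.

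Then (3.2) gives $|\partial_\ell d_2|\le C\tau^2$ and $|\nabla_\theta\partial_\ell d_2|\le C\tau^2\zeta$ if $\sigma=1$. The same bounds hold with an extra factor $\zeta^2$ if $\sigma=0$. Integrating in $\ell$ proves the gradient estimates on $\{\ell\le4r\}$.

On this set we thus have $u=\ell(1+O(\tau_r))$ and $|du|_g=1+O(\tau_r^3)$. The $g$-gradient line of $-u$ from a point with $\ell\le2r$ stays in the set. It reaches $p$ with length at most $u/(1-C\tau_r^3)$. ∎

The ball of radius $r$ contains the region $\{\hat u<r\}$. Expanding the volume of this region, as we do in Lemma 4.1, produces the quadratic form
$$\mathcal Q_r(h)=\frac n2r\|\varphi\|^2+\mathbb E\Big[-d_2+\frac12a\,d_1-n\varphi\,d_1+\frac{n-1}2\frac{s'}s\,d_1^2\Big]_{\ell=r}. \tag{3.3}$$
It involves only $h$ and $\nabla h$, and it is continuous on $H^1(M)$.

### 3.2. Contribution of the correction

**Proposition 3.2.** *Let $h=\sum T_i+2\varphi g_0$, where the $T_i$ are orthogonal $tt$-eigentensors of the Einstein operator. Then*
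$$\mathcal Q_r(h)=\sum_i\mathcal Q_r(T_i)+\mathcal Q_r(2\varphi g_0).$$
*Each $\mathcal Q_r(T_i)$ is given by (1.1), with $\Psi=\Psi_\Lambda$ and $\Lambda=\kappa+(2n+2)\sigma$. For $h=2\varphi g_0$,*
$$\mathcal Q_r(h)=\frac{n-1}2\Big(r-\frac s{s'}\Big)\|\varphi\|^2+\frac12\int_0^r\mathbb E|\nabla^\perp d_1|^2d\ell+\frac{n-1}2\frac{s'}s\,\mathbb E\Big(d_1-\frac s{s'}\varphi\Big)^2, \tag{3.4}$$
*where the first and last terms are evaluated at $\ell=r$.*

*Proof.* By continuity we may assume that the sum is finite. Let $a_i=T_i(\partial_\ell,\partial_\ell)$, and let $f(t)$ denote the value of $f$ at distance $t$ along the ray.

*Mixed terms.* By Lemma 2.2 (i) and the invariance of Liouville's measure, $\mathbb E[\varphi(t)a_i(t')]=0$ for all $t,t'$.

Next, $a_i(0)$ is a spherical harmonic of degree two, so $\Delta_\theta a_i(0)=-2na_i(0)$. Multiplying Lemma 2.2 (ii) for $a_j$ by $a_i(0)$ and averaging, we see that $\mathbb E[a_i(0)a_j(t)]$ solves (2.2). Its value at $t=0$ is $\frac2{n(n+2)}\overline{\langle T_i,T_j\rangle}$. So it vanishes identically for $i\ne j$.

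Now consider the mixed terms in (3.3), using the first form of (3.2). The terms $T_i(\partial_\ell,\nabla d_1)$ are rewritten by Lemma 2.2 (i). Products of angular gradients are integrated by parts in $\theta$ and rewritten by Lemma 2.2 (ii). What remains are integrals and derivatives of the correlations above, and the averages $\mathbb E\langle T_i\partial_\ell,T_j\partial_\ell\rangle=\frac1n\overline{\langle T_i,T_j\rangle}$. Hence all mixed terms vanish.

*One eigentensor.* Let $h=T$ have eigenvalue $\kappa$, and put
$$P(t)=\mathbb E[a(0)a(t)]=P_0\psi_\Lambda(t),\qquad P_0=\frac{2\|T\|^2}{n(n+2)},\qquad D=\mathbb E\,d_1^2,\qquad G=\mathbb E|\nabla_\theta d_1|^2 .$$
By (3.1) and invariance,
$$D'=\mathbb E[d_1a]=\tfrac12P_0\Psi_\Lambda,\qquad D''=\tfrac12P,\qquad\mathbb E[d_1\partial_\ell a]=\tfrac12(P-P_0),\qquad\mathbb E[d_1\partial_\ell^2a]=\tfrac12P' .$$
Lemma 2.2 gives
$$G'=-\mathbb E[d_1\Delta_\theta a]=\tfrac12s^2P'+\tfrac{n+3}2ss'(P-P_0)+(2n+\Lambda s^2)D',$$
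$$\mathbb E\,T(\partial_\ell,\nabla d_1)=D''+n\frac{s'}sD' .$$
Also $\mathbb E|T\partial_\ell|^2=\frac{n+2}2P_0$ and $\mathbb E|\nabla d_1|^2=\frac14P_0+s^{-2}G$.

Let $q(\ell)=\mathcal Q_\ell(T)=-\mathbb E\,d_2+\frac12D'+\frac{n-1}2\frac{s'}sD$. From (3.2) and $(s'/s)'=-s^{-2}$ we obtain
$$s^2q'=\tfrac{n+3}8P_0s^2+\tfrac12G-\tfrac14s^2P-\tfrac{n+1}2ss'D'-\tfrac{n-1}2D .$$
We differentiate once more, using $(ss')'=1+2\sigma s^2$. The terms containing $P_0$, $P$ and $P'$ cancel, leaving
$$(s^2q')'=\Big(\frac\Lambda2-(n+1)\sigma\Big)s^2D'=\frac\kappa2s^2D' .$$
Both $q$ and $s^2q'$ vanish at $0$, and $\int_t^rs^{-2}=\frac{s(r-t)}{s(t)s(r)}$. Two integrations give (1.1).

*The conformal part.* Here $a=2\varphi$ and $\partial_\ell d_2=\frac12\varphi^2-\frac12|\nabla^\perp d_1|^2$. Inserting this in (3.3) and completing the square gives (3.4). ∎

Define $\rho(r)=r^3$ for $r\le1$ and $\rho(r)=r^{2-\sigma}$ for $r\ge1$.

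**Proposition 3.3.** *For $h$ as in Lemma 2.1, with $\eta$ small, one has $\mathcal Q_r(h)\ge c\,\rho(r)\,\varepsilon^2$ for all $r>0$.*

*Proof.* Since $\kappa\ge\kappa_0$, Lemma 2.3 gives $\kappa\Psi_\Lambda(t)\ge c\min\{t,1\}$. On $[r/4,3r/4]$ the kernel in (1.1) is at least $cr$ if $\sigma=0$, and at least $c\min\{r,1\}$ if $\sigma=1$. Therefore $\mathcal Q_r(T)\ge c\rho(r)\|T\|^2$.

For the conformal part with $\sigma=1$, use (3.4) and $r-\tanh r\ge c\rho(r)$.

If $\sigma=0$, write $\varphi=\sum\varphi_\xi e^{i\xi\cdot x}$. By Parseval's identity,
$$\mathbb E|\nabla^\perp d_1|^2=\sum_\xi\frac{|\varphi_\xi|^2}{|S^{n-1}|}\int|\xi^\perp|^2\,\Big|\int_0^\ell\frac t\ell\,e^{it\,\xi\cdot\theta}dt\Big|^2d\theta .$$
The directions with $|\xi\cdot\theta|\le\min\{1/\ell,|\xi|/2\}$ have measure at least $c\min\{1,(|\xi|\ell)^{-1}\}$. For them the integrand is at least $c|\xi|^2\ell^2$. The non-zero frequencies are bounded away from zero, so
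$$\mathbb E|\nabla^\perp d_1|^2\ge c\min\{\ell^2,\ell\}\,\|\varphi-\bar\varphi\|^2 .$$
By (2.1), $\|\varphi-\bar\varphi\|\ge\frac12\|\varphi\|$. We conclude by (3.4). ∎

**Remark 3.4.** Suppose the last square in (3.2) is dropped, that is, the rays are kept straight. For $\sigma=0$ the value on an eigentensor becomes
$$-\tfrac{n+1}8P_0r+\tfrac12D'+\tfrac{n-1}{2r}D .$$
This is negative, because $D'<\frac12P_0r$ and $D<\frac14P_0r^2$.

## 4. Expansion of the volume and proofs of the theorems

### 4.1. Radii below a power of $1/\varepsilon$

In the first lemma $h$ is arbitrary, as at the beginning of Section 3.

**Lemma 4.1.** *Let $r\ge r_0>0$, let $\tau_r$ be small in terms of $r_0$, and set $Z=|d_1|+\tau_r^2r$ at $\ell=r$. Then, with $C=C(r_0)$,*
$$\bar V_g(r)\ge\overline{e^{n\varphi}}\,b(r)+b'(r)\Big\{\mathcal Q_r(h)-r\big(\bar\varphi+\tfrac n2\|\varphi\|^2\big)-C\,\mathbb E\big[\tau_r^3r+\tau_r^2rZ+Z^3\big]\Big\}.$$

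*Proof.* Fix $(p,\theta)$. On $[0,2r]$ we have $\partial_\ell\hat u=1+\frac a2+O(\tau_r^2)$ and $|\partial_\ell a|\le C\tau$. So $\hat u=r$ at a unique point $\ell=r-x$, with $|x|\le r/2$. By Lemma 3.1, the ball contains the ray up to this point.

Let $F=\hat u(r)-r$, so that $|F|\le CZ$. Evaluating $a,d_1,d_2$ at $r$, we have
$$F=x(1+O(\tau_r)),\qquad F=x\big(1+\tfrac a2\big)+O(\tau x^2+\tau_r^2|x|).$$
It follows that $|x|\le CZ$, that $x-d_1=O(\tau_r^2r+\tau_rZ)$, and that
$$x=d_1+d_2-\tfrac12ad_1+O(\tau_r^3r+\tau_r^2Z+\tau_rZ^2),\qquad x^2=d_1^2+O(\tau_r^2rZ+\tau_rZ^2).$$

The volume density along the ray is $w=e^{n\varphi}s^{n-1}$. On $[r/2,3r/2]$ we have $|w''|\le Cs(r)^{n-1}$, except when $\sigma=1$ and $\ell>r$, where instead $w''\ge0$. In all cases Taylor's formula gives
$$\int_0^{r-x}w\ \ge\ \int_0^rw-xw(r)+\tfrac12x^2w'(r)-C|x|^3s(r)^{n-1}.$$
Here $w(r)=s^{n-1}(1+n\varphi+O(\tau^2))$ and $w'(r)=s^{n-1}\big((n-1)s'/s+O(\tau)\big)$.

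We substitute the expansions of $x$ and $x^2$, and use $\tau_r^2Z+\tau_rZ^2\le2(\tau_r^3+Z^3)$. Averaging over $(p,\theta)$, with $\mathbb E\,d_1=r\bar\varphi$, yields the claim. ∎

From now on $h$ is as in Lemma 2.1, with $\eta$ small and $\varepsilon>0$. Put
$$R=\varepsilon^{-1/10}\ \text{ if }\sigma=0,\qquad R=\varepsilon^{-3/2}\ \text{ if }\sigma=1 .$$

**Proposition 4.2.** *For $0<r\le R$ one has $\bar V_g(r)\ge b(r)+c\,b'(r)\rho(r)\,\varepsilon^2$.*

*Proof. The case $r\le1$.* Let $g_t=g_0(e^{th}\cdot,\cdot)$ and $f(t)=\bar V_{g_t}(r)$. The exponential maps of $g_t$ are injective on unit balls in $\tilde M$. So $V_{g_t}(p,r)$ is the integral of $\det A$, where
$$A(\ell)=\ell\,\mathrm{Id}-\int_0^\ell(\ell-z)\,\mathcal R_t(z)A(z)\,dz,$$
and $\mathcal R_t$ is the Jacobi operator along a $g_t$-geodesic in a parallel frame. For $1\le j\le3$ we have $|\partial_t^j\mathcal R_t|\le C\tau^j$, and hence $|\partial_t^jA|\le C\tau^j\ell^3$. Consequently $|f'''|\le C\tau^3r^{n+2}$.

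Now fix $r$, apply Lemma 4.1 to $th$, and let $t\to0$ from both sides. This gives
$$f'(0)=\bar\varphi\,(nb-rb'),\qquad\tfrac12f''(0)\ge b'\mathcal Q_r(h)+\tfrac n2\|\varphi\|^2(nb-rb').$$
Since $nb-rb'=O(r^{n+2})$, Taylor's formula and (2.1) imply
$$f(1)\ge b+b'\mathcal Q_r(h)-C\tau^3r^{n+2}.$$
As $\tau^3\le C\varepsilon^{2.97}$, the claim follows from Proposition 3.3.

*The case $1\le r\le R$, $\sigma=0$.* Here $\tau_r$ is small and $Z\le C\tau_rr$. By (2.1), the braces in Lemma 4.1 contain $\mathcal Q_r(h)+O(\tau^3r^9)$. Moreover $\tau^3r^9\le C\varepsilon^{0.27}\cdot\varepsilon^2r^2$, so Proposition 3.3 applies again.

*The case $1\le r\le R$, $\sigma=1$.* We use the moment bound for Anosov flows [MT12]: if $f$ is Lipschitz on $SM$ with zero mean, its integral along orbits of length $r\geq1$ has $L^4$ norm $O(\sqrt r)$. By the uniform boundedness principle, this norm is at most $C\|f\|_{\rm Lip}\sqrt r$.

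The function $a$ has Lipschitz norm $O(\tau)$ and mean $2\bar\varphi=O(\tau^2)$. Since $\tau^2r\le1$, we obtain $\|Z\|_{L^4}\le C\tau\sqrt r$. The error in Lemma 4.1 is then at most
$$C\tau^3r^{3/2}\le C\varepsilon^{0.22}\cdot\varepsilon^2r,$$
and we conclude as before. ∎

### 4.2. Large radii

In the hyperbolic case, the growth at large radii is determined by the volume entropy $\delta$ of $g$.

**Lemma 4.3.** *If $\sigma=1$ and $\tau$ is small, then for all $p$ and all $r\ge1$,*
$$V_g(p,r)=(1+O(\tau))\,e^{(\delta-n+1)r}\,b(r).$$

*Proof.* In this proof all metric notions refer to $g$. The sectional curvature lies in $[-k_+^2,-k_-^2]$, where $k_\pm=1\pm C\tau$. So $\delta=n-1+O(\tau)$. The Busemann functions $B_\xi(\cdot,p)$, normalized to vanish at $p$, are $C^2$ and satisfy $\Delta B_\xi=n-1+O(\tau)$ [HI77].

The Patterson–Sullivan construction (see [Yu96]) gives non-zero finite measures $\mu_p$ on $\partial_\infty\tilde M$. They are equivariant under deck transformations and satisfy $d\mu_y=e^{-\delta B_\xi(y,p)}d\mu_p$. Their total mass $N(p)$ is a function on $M$, and
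$$\Delta N(p)=\int(\delta^2-\delta\Delta B_\xi)\,d\mu_p=O(\tau)N(p).$$
By Green's representation formula, $N$ is constant up to a factor $1+O(\tau)$. Integrating $N$ over the ball, we find that $V_g(p,r)$ is $1+O(\tau)$ times the $\mu_p$-mean of
$$\int_{B(p,r)}e^{-\delta B_\xi(y,p)}dy=e^{\delta r}I,\qquad I:=\int_{B(p,r)}e^{-\delta B_\xi(y,x)}dy .$$
Here $x$ is the point at distance $r$ from $p$ on the ray towards $\xi$.

Use polar coordinates $(t,\omega)$ about $x$, and let $\beta$ be the angle between $\omega$ and the direction of $p$. By the hinge and volume comparison theorems, $I$ lies between $I(k_+,k_-)$ and $I(k_-,k_+)$, where
$$I(k,k')=\iint_{\{\cos\beta>\coth(kr)\tanh(kt/2)\}}(\cosh kt+\sinh kt\cos\beta)^{-\delta/k}\Big(\frac{\sinh k't}{k'}\Big)^{n-1}dt\,d\omega .$$

Substitute $t\to t/k$. The domain becomes that of the same integral in $\mathbb H^n$ at radius $kr$, and the integrand differs from the hyperbolic one by a factor $e^{O(\tau(1+t))}$.

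The hyperbolic integral equals $e^{-(n-1)kr}b(kr)$, because $e^{-(n-1)B_\xi}$ is harmonic on $\mathbb H^n$. On the domain we have $\cos\beta>0$ and $1-\cos\beta<2e^{-t}$. So the hyperbolic integrand, integrated in $\omega$, is at most $Ce^{-(n-1)t/2}$. It follows that
$$I(k,k')=e^{-(n-1)kr}b(kr)+O(\tau).$$
Finally, for $r\geq1$ the function $e^{-(n-1)r}b(r)$ is bounded below and has exponentially decaying derivative. Hence $I=(1+O(\tau))e^{-(n-1)r}b(r)$. ∎

*Proof of Theorem 1.3 (ii).* If $\sigma=1$, the metric $g$ is negatively curved, so $V_g(p,r)/r^n$ is strictly increasing in $r$. Thus $V_{\lambda^2g}(r)<V_g(r)$ for $\lambda>1$, and we may assume $\mathrm{Vol}(g)=\mathrm{Vol}(g_0)$.

Apply Lemma 2.1. If $\varepsilon=0$, then $g$ has constant curvature $-\sigma$. Otherwise we show that $\bar V_g(r)>b(r)$ for all $r$. By Proposition 4.2, only $r\ge R$ remains.

*The hyperbolic case.* Proposition 4.2 gives $\bar V_g(R)\ge(1+c\varepsilon^{1/2})b(R)$. Since $\tau\le C\varepsilon^{0.99}$, Lemma 4.3 implies
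$$e^{(\delta-n+1)R}\ge1+\tfrac c2\varepsilon^{1/2}.$$
The same lower bound then holds with any $r\ge R$ in place of $R$. A second application of Lemma 4.3 gives $V_g(p,r)>b(r)$.

*The flat case.* Choose $L\in[R/2,R]$ with $r/L\in\mathbb N$. Cut the ray $p+\ell\theta$ into segments of length $L$. On each segment, use the function $\hat u$ of Lemma 3.1 based at its initial point, and concatenate these functions into a continuous function $\tilde u$. By the triangle inequality,
$$\operatorname{dist}_g(p,p+\ell\theta)\le\tilde u(\ell),\qquad\text{and}\qquad\tilde u'=1+O(\tau+\tau_L^2)=1+O(\tau).$$
With $F=\tilde u(r)-r=O(\tau r)$, the ball therefore contains the ray up to $\ell=r-F+O(\tau^2r)$. Since $\overline{e^{n\varphi}}=1$, we obtain
$$\bar V_g(r)\ge b(r)\Big(1-\frac nr\,\mathbb EF-C\tau^2\Big).$$
By translation invariance,
$$\frac1r\mathbb EF=\bar\varphi+\frac1L\mathbb E\,d_2(L)+C_0\tau_L^3 .$$
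By (3.3) and Proposition 3.3,
$$\mathbb E\,d_2(L)=-\mathcal Q_L(h)+O(\tau^2L)\le-c\varepsilon^2L^2+C\tau^2L .$$
Now $\varepsilon^2L\ge\frac12\varepsilon^{1.9}$, while $|\bar\varphi|+\tau^2+\tau_L^3\le C\varepsilon^{1.98}$. Hence $\bar V_g(r)>b(r)$. ∎

### 4.3. Conformal metrics and the two-dimensional case

In conformal directions no smallness is needed. Theorem 1.3 (i) is contained in the next result.

**Proposition 4.4.** *Let $(M^n,g_0)$, $n\ge2$, be closed and connected, with sectional curvature at most $-\sigma$. Let $g=e^{2\varphi}g_0$, with $\mathrm{Vol}(g)\le\mathrm{Vol}(g_0)$ if $\sigma=1$. Then for every $r>0$,*
$$\int_MV_g(p,r)\,e^{\varphi}d\mu_{g_0}\ \ge\ b(r)\int_Me^\varphi d\mu_{g_0}. \tag{4.1}$$
*Equality implies that $g$ has constant curvature $-\sigma$.*

*Proof.* Let $X$ be the geodesic vector field of $g_0$ on $SM$, and let $\Phi_t$ be the flow of $e^{-\varphi}X$. Since $X$ preserves Liouville's measure $d\mu_{g_0}d\theta$, the flow $\Phi_t$ preserves the probability measure proportional to $e^\varphi d\mu_{g_0}d\theta$. Write $\mathbb E_\varphi$ for the corresponding mean.

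For $v=(p,\theta)$ set
$$\alpha_t=e^{-\varphi(\Phi_tv)},\qquad\ell_t=\int_0^t\alpha_z\,dz .$$
The curve $t\mapsto\exp_p(\ell_t\theta)$ is a $g_0$-geodesic traversed at unit speed for $g$. So the $g$-ball of radius $r$ in $\tilde M$ contains the region $\{\ell<\ell_r(\theta)\}$.

By the theorems of Cartan–Hadamard and Günther, $\exp_p$ is a diffeomorphism onto $\tilde M$, and its Jacobian in polar coordinates is at least $s(\ell)^{n-1}$. Changing variable from $\ell$ to $t$, we get
$$V_g(p,r)\ge\int d\theta\int_0^{\ell_r}e^{n\varphi}s(\ell)^{n-1}d\ell=\int d\theta\int_0^r\Big(\frac{s(\ell_t)}{\alpha_t}\Big)^{n-1}dt . \tag{4.2}$$
By Jensen's inequality for the power $n-1$, it suffices to prove that
$$\mathbb E_\varphi\Big[\frac{s(\ell_t)}{\alpha_t}\Big]\ge s(t). \tag{4.3}$$

By invariance, $\mathbb E_\varphi\log\alpha_z$ does not depend on $z$. Therefore
$$\mathbb E_\varphi\Big[\frac{\ell_t}{\alpha_t}\Big]=\int_0^t\mathbb E_\varphi\Big[\frac{\alpha_z}{\alpha_t}\Big]dz\ge\int_0^t\exp\Big(\mathbb E_\varphi\log\frac{\alpha_z}{\alpha_t}\Big)dz=t . \tag{4.4}$$
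This is (4.3) for $\sigma=0$.

If $\sigma=1$, invariance and Hölder's inequality give
$$\bar\alpha:=\mathbb E_\varphi\alpha_z=\frac{\mathrm{Vol}(g_0)}{\int_Me^\varphi d\mu_{g_0}}\ge\Big(\frac{\mathrm{Vol}(g_0)}{\mathrm{Vol}(g)}\Big)^{1/n}\ge1 .$$
For $j\ge2$ the function $(x,y)\mapsto x^j/y$ is convex on the positive quadrant. Hence
$$\mathbb E_\varphi\Big[\frac{\ell_t^{\,j}}{\alpha_t}\Big]\ge\frac{(t\bar\alpha)^j}{\bar\alpha}\ge t^j . \tag{4.5}$$
The Taylor coefficients of $\sinh$ are non-negative. Summing (4.4) and (4.5) over the odd powers proves (4.3), and with it (4.1).

Suppose that equality holds. Equality in (4.4) forces $\alpha_z=\alpha_t$, so $\varphi$ is constant along geodesics and hence constant. If $\sigma=1$, equality in (4.5) gives $\bar\alpha=1$, that is, $\varphi=0$. Equality in (4.2) makes the Jacobian equal to $s^{n-1}$ for small $\ell$, so $\mathrm{Ric}(g_0)=-(n-1)\sigma g_0$. Together with the curvature bound, this shows that $g_0$, and so $g$, has constant curvature $-\sigma$. ∎

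*Proof of Theorem 1.1.* The statement is invariant under scaling, so we may assume $\bar K=-\sigma$. By uniformization, $g$ is conformal to a metric $g_0$ of curvature $-\sigma$. If $\sigma=1$, the Gauss–Bonnet formula gives $\mathrm{Area}(g_0)=2\pi|\chi|=\mathrm{Area}(g)$. Proposition 4.4 now applies. ∎

*Proof of Corollary 1.2.* Let $A=\mathrm{Area}(g)$ and $r=\mathrm{sys}(g)/2$. Open balls of radius $r$ in $\tilde M$ project injectively to $M$. Theorem 1.1, with $\bar K=-2\pi|\chi|/A$, therefore gives
$$A\ \ge\ V_g(r)\ \ge\ \frac A{|\chi|}\Big(\cosh\big(r\sqrt{2\pi|\chi|/A}\,\big)-1\Big).$$
This is the first inequality of the corollary.

The function $y^2/(\cosh y-1)$ is decreasing, so the bound is largest when $|\chi|=1$. There it equals
$$\tfrac2\pi\log^2(2+\sqrt3)=1.1041\ldots<\tfrac2{\sqrt3}.$$
The remaining surfaces are the torus, covered by Loewner's theorem, and the Klein bottle, where $\mathrm{sys}^2\le\frac\pi{2\sqrt2}\mathrm{Area}$ by [Ba86]. ∎
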